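# On free absorption and uniqueness of the free quasi-free state for free Araki–Woods factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when a free Araki–Woods factor with continuous spectrum determines its free quasi-free state. We introduce a translation property of the spectral measure and show that it forces the factor to absorb every amenable tracial von Neumann algebra under free products. For representations that are not mixing the property is also necessary, and in its absence all free quasi-free states on the factor are unitarily conjugate. We exhibit continuous measures $\mu$, all of whose convolution powers are singular, with $\Gamma(\mu,1)''\cong\Gamma(\mu+\delta_0,1)''$. Hence the joint measure class is not an isomorphism invariant, even for singular spectrum.

## 1 Introduction

Shlyakhtenko [Shl97] constructed from every orthogonal representation $U$ of $\mathbb R$ of dimension at least two a *free Araki–Woods factor* $\Gamma(U)''$ with a *free quasi-free state* $\varphi_U$. One also writes $\Gamma(\mu,m)''$, where $\mu$ is the spectral measure of $U$ and $m$ its multiplicity function. He classified these factors for non-trivial almost periodic representations. Their classification in general is a long-standing problem, see [Shl04, Vae05, HSV19].

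The basic difficulty is to decide whether the factor remembers the state. If it does, then the *joint measure class* of the convolution powers $\mu^{*k}$, $k\ge1$, is an invariant. Houdayer, Shlyakhtenko and Vaes [HSV19, Theorem A] proved that this is so when $\mu$ has an atom different from $0$. Their method needs a non-amenable centraliser. It does not apply if $\mu$ is continuous, and it cannot distinguish such a representation $U$ from $U\oplus\mathbb 1$, where $\mathbb 1$ is the trivial one dimensional representation. They asked whether $\Gamma(U)''\cong\Gamma(U\oplus\mathbb 1)''$ for the regular representation. Chakraborty [Cha26] recently proved this for all non-zero $U$ with absolutely continuous spectrum. All of these give a single factor, whose core is the stabilised free group factor. We know of no result in the literature deciding the question for a singular continuous measure.

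We answer it for every representation with continuous spectrum that is not mixing, and both answers occur. For a finite measure $\mu$ on $\mathbb R$ put
$$d_\mu(r)=\|\mu*\delta_r-\mu\|,$$
using the total variation norm. We call $\mu$ *self-translating* if for every $\varepsilon>0$ there is $r_0\in\mathbb R$ such that
$$\mu\big(\{r\mid d_\mu(r-r_0)<\varepsilon\}\big)>0 .$$
This depends only on the class of $\mu$. Absolutely continuous measures are self-translating, because translation is continuous on $L^1(\mathbb R)$.

**Theorem A** (See Theorem 4.2). *Let $U$ have a continuous, self-translating spectral measure. Then $(Q,\tau)*(\Gamma(U)'',\varphi_U)\cong\Gamma(U)''$ for every amenable von Neumann algebra $Q$ with a faithful normal tracial state $\tau$.*

Call a state on a factor $M$ *free quasi-free* if it corresponds to $\varphi_{U'}$ under some isomorphism $M\cong\Gamma(U')''$, for some representation $U'$. Our main result is the following dichotomy.

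**Theorem B** (See Theorem 5.6). *Let $U$ have continuous spectral measure $\mu$ and assume that $U$ is not mixing. The following are equivalent.*

1. *$\mu$ is self-translating.*
2. *$\Gamma(U)''$ absorbs every amenable tracial von Neumann algebra as in Theorem A.*
3. *$\Gamma(U\oplus\mathbb 1)''\cong\Gamma(U)''$.*
4. *$\Gamma(U)''$ has a free quasi-free state that is not unitarily conjugate to $\varphi_U$.*

There are singular self-translating measures. For $0<\alpha\le1$ let $\mu_\alpha$ be the law of $\sum_{n\ge1}k_n2^{-n^2}$, where the $k_n$ are independent random integers and $\mathbb P(k_n=k)$ is proportional to $\exp(-|k|2^{-\alpha n})$. For a non-empty countable set $\Sigma\subset(0,1]$ let $\mu_\Sigma$ be a convex combination of the $\mu_\alpha$, $\alpha\in\Sigma$, with strictly positive weights.

**Theorem C** (See Theorem 6.1). *The measure $\mu_\Sigma$ is continuous and all its convolution powers are singular. We have*
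$$\Gamma(\mu_\Sigma,1)''\cong\Gamma(\mu_\Sigma+\delta_0,1)''$$
*if and only if $\Sigma$ has no least element. The sets without a least element give continuum many non-isomorphic factors.*

So a free Araki–Woods factor with singular spectrum need not remember its joint measure class, nor whether its free quasi-free state has trivial centraliser. The assumption that $U$ is not mixing enters Theorem B only in the implication from (4) to (1). We do not know whether that implication holds for mixing representations.

The proof of Theorem A follows the scheme of [Cha26], which uses the approximation argument of [Ope26, Shl26]. One conjugates a finite dimensional part of $Q$ into $\Gamma(U)''$ and undoes the effect on most generators by a second automorphism. In [Cha26] that automorphism comes from the algebra $L^\infty(\mathbb R)$ acting on the regular representation, which has no counterpart for a general measure. We construct it in Section 4 from the partial translations of Section 3. It multiplies some free generators by words in the others and compensates the resulting shift of frequencies. For pure point spectrum, changes of generators of this kind appear in [Shl97] and, as changes of basis in a free group, in [Rau12, Section 4.1].

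Section 5 contains the converse. It uses a Fock space form of the $14\varepsilon$ argument (compare [Vae05]), the conjugacy criterion of [HSV19] and Popa's malleability argument [Pop06]. Its central step extracts a total variation estimate for $\mu$ from automorphisms that are close to the identity but change the class of the state. Section 6 treats the examples.

## 2 Preliminaries

Von Neumann algebras have separable predual, states are faithful and normal, and inner products are linear in the first variable.

### 2.1 States and cocycles

We refer to [Tak03] for modular theory. Let $L^2(M)$ be the standard form, with right action $\zeta x=Jx^*J\zeta$. Let $\Omega_\varphi$ be the canonical vector of a state $\varphi$ and $M^\varphi$ its centraliser. We identify an automorphism with its canonical implementing unitary, which commutes with $J$. The topology of $\operatorname{Aut}(M)$ is then the weak, equivalently the strong, operator topology. If $w_t=[D\psi:D\varphi]_t$, then
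$$\Delta_{\psi,\varphi}^{it}=w_t\Delta_\varphi^{it},\qquad \Delta_\psi^{it}\zeta=w_t(\Delta_\varphi^{it}\zeta)w_t^*,\qquad \Delta_{\psi,\varphi}^{it}\Omega_\psi=\Omega_\psi w_t. \tag{2.1}$$
In particular,
$$\|w_t\Omega_\varphi-\Omega_\varphi w_t\|\le2\|\Omega_\psi-\Omega_\varphi\|\quad\text{for all }t. \tag{2.2}$$
We repeatedly use that a tensor product of unitary representations of $\mathbb R$ has no eigenvector if one of its factors has none.

**Lemma 2.1.** *Assume that $M^\varphi=\mathbb C$ and that $M^\psi$ is trivial or diffuse. Then $\Delta_{\psi,\varphi}$ has an eigenvector if and only if $\psi$ and $\varphi$ are unitarily conjugate.*

*Proof.* Given an eigenvector with eigenvalue $e^\lambda$, choose $x\in M$ with $x\Omega_\varphi$ not orthogonal to it. Averaging $e^{-i\lambda t}w_t\sigma_t^\varphi(x)$ gives $y\ne0$ with $w_t\sigma_t^\varphi(y)=e^{i\lambda t}y$. Then $y^*M^\psi y\subset M^\varphi=\mathbb C$ and $yy^*\in M^\psi$. After scaling, $y$ is an isometry and $yy^*$ is a minimal projection of $M^\psi$. So $y$ is unitary, and it conjugates $\varphi$ to $\psi$. Conversely, if a unitary $y$ does so, then $y\Omega_\varphi$ is an invariant vector. ∎

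The next statement is the case $q=1$ of [HSV19, Theorem 3.1] in the form proved there. That proof first derives an inequality from an intertwining assumption, and afterwards uses only this inequality, of which our hypothesis is a special case.

**Theorem 2.2** (See Theorem 3.1 of [HSV19] and its proof). *Let $E:M\to N$ be a $\varphi$-preserving conditional expectation and $w_t=[D\psi:D\varphi]_t$. Assume that $\inf_t\varphi(E(w_t)E(w_t)^*)>0$. Then there are a faithful positive $\omega\in N_*$ and a non-zero partial isometry $z\in M$ such that $z^*z\in M^\psi$, $zz^*\in M^{\omega\circ E}$ and $\psi(z^*zx)=\omega(E(zxz^*))$ for all $x\in M$.*

### 2.2 Free Araki–Woods factors

We realise the complexification of $U$ on $H=\bigoplus_{k\ge1}L^2(\{m\ge k\},\mu)$, where $\mu$ is a symmetric probability measure and $m\geq1$. Here $U_t=e^{itP}$ with $(P\xi)(p)=p\xi(p)$, and the conjugation is $(I\xi)(p)=\overline{\xi(-p)}$. The representation is *weakly mixing* if $\mu$ is continuous and *mixing* if $\hat\mu(t)\to0$ as $|t|\to\infty$.

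Put $S=Ie^{P/2}$. On the full Fock space $\mathcal F(H)$ with vacuum $\Omega$, denote by $\ell(\xi)$ and $r(\xi)$ the left and right creation operators. Then $\Gamma(U)''=\Gamma(H)''$ is generated by
$$W(\xi)=\ell(\xi)+\ell(S\xi)^*,\qquad \xi\in\operatorname{dom}S,$$
and $\varphi_U$ is the vacuum state. We have $\Delta^{it}=\mathcal F(U_t)=\bigoplus_nU_t^{\otimes n}$, and $J$ reverses tensors and applies $I$ to each factor. Direct sums of representations give free products [Shl97]. If $U$ is weakly mixing, the centraliser of $\varphi_U$ is trivial and that of $\varphi_{U\oplus\mathbb 1}$ is the diffuse abelian algebra $\Gamma(\mathbb 1)''$.

**Theorem 2.3** (Corollary C of [HSV19]). *All states on $\Gamma(U)''$ have amenable centraliser if and only if $U$ is weakly mixing or the sum of a weakly mixing representation and $\mathbb 1$.*

### 2.3 Free products with a free Araki–Woods factor

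Let $(M,\varphi)=(N,\varphi)*(\Gamma(H)'',\varphi_U)$, with expectation $E_N$, and put $L=L^2(N)$. Sorting reduced words by their number of letters from $H$ gives
$$L^2(M)=\bigoplus_{n\ge0}L\otimes(H\otimes L)^{\otimes n}=L\oplus(L\otimes\mathcal X\otimes L),\qquad \mathcal X=H\otimes\bigoplus_{n\ge0}(L\otimes H)^{\otimes n}, \tag{2.3}$$
see [Cha26, Section 3.1]. The left and right actions of $N$ are on the outer factors. The formula for $W(\xi)$ remains valid with $\ell(\xi)\zeta=\Omega\otimes\xi\otimes\zeta$. Again $\Delta^{it}$ acts factor by factor and $J$ reverses the order. Let $U^{\mathcal X}$ be the resulting representation on $\mathcal X$. By (2.1), for faithful positive $\omega,\omega'\in N_*$,
$$\Delta^{it}_{\omega\circ E_N,\,\omega'\circ E_N}=\Delta^{it}_{\omega,\varphi}\otimes U^{\mathcal X}_t\otimes\Delta^{it}_{\varphi,\omega'}\quad\text{on }L\otimes\mathcal X\otimes L. \tag{2.4}$$

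The following two lemmas are due to Chakraborty. We include short proofs.

**Lemma 2.4** (See Lemma 3.2 of [Cha26]). *Let $V$ be an $N$-$N$-bimodular unitary on $L\otimes H\otimes L$ commuting with $J$ and all $\Delta^{it}$. Then some $\varphi$-preserving automorphism of $M$ fixes $N$ pointwise and acts as $V$ on $L\otimes H\otimes L$.*

*Proof.* We have $V\in N'\bar\otimes B(H)\bar\otimes N$. On the $n$-th summand of (2.3), let $V$ act on each copy of $H$ together with its two neighbours. These $n$ unitaries commute, and their products define a bimodular unitary $\mathcal V$ on $L^2(M)$ that is the identity on $L$.

Put $X=\mathcal VW(\xi)\mathcal V^*$. Then $X=a+b^*$, where $a$ and $b$ replace the first tensor factor $\zeta$ by $V(\Omega\otimes\xi\otimes\zeta)$ and $V(\Omega\otimes S\xi\otimes\zeta)$. An operator $Y=JW(\eta)J$ creates and annihilates at the right end. So $[X,Y]$ vanishes on $L^\perp$ and maps $L$ into $L$. Since $V$ commutes with the Tomita operator, $X^*\Omega=J\Delta^{1/2}X\Omega$. Hence $\langle[X,Z]\Omega,\Omega\rangle=0$ for all $Z\in M'$. Taking $Z\in(JNJ)Y(JNJ)$ gives $[X,Y]=0$. Thus $X\in M$ and $\mathcal VM\mathcal V^*\subset M$. The same argument applies to $V^*$. ∎

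**Lemma 2.5** (See Lemma 3.4 of [Cha26]). *Let $M\subset\mathcal M$ be an inclusion with expectation. Assume that $\gamma_j\in\operatorname{Aut}(\mathcal M)$ satisfy $\gamma_j\zeta\to\zeta$ for all $\zeta\in L^2(M)$ and $\operatorname{dist}(\eta,\gamma_jL^2(M))\to0$ for all $\eta\in L^2(\mathcal M)$. Then $M\cong\mathcal M$.*

*Proof.* Let $(\zeta_k)$ and $(\eta_k)$ be dense in $L^2(M)$ and $L^2(\mathcal M)$. Choose inductively $Z_k=\gamma_{j_1}\cdots\gamma_{j_k}$ and $\zeta'_k\in L^2(M)$ such that $\|Z_k\zeta_k'-\eta_k\|<2^{-k}$ and $\gamma_{j_k}$ moves $\zeta_i,\zeta_i'$, $i<k$, by less than $2^{-k}$. On $L^2(M)$ the $Z_k$ converge strongly to an isometry $Z$ with $\|Z\zeta_k'-\eta_k\|<2^{1-k}$. So $Z$ maps onto $L^2(\mathcal M)$. For $x\in M$ we have $Z_kxZ_k^*\to ZxZ^*$ strongly, so $ZMZ^*\subset\mathcal M$. As $Z$ intertwines the modular conjugations, also $ZM'Z^*\subset\mathcal M'$. ∎

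## 3 Self-translating measures

The function $d_\mu$ is even, subadditive and lower semicontinuous. The first lemma shows that being self-translating depends only on the measure class.

**Lemma 3.1.** *If $\nu\ll\mu$ are non-zero finite measures and $d_\mu(r_n)\to0$, then $r_n\to0$ and $d_\nu(r_n)\to0$.*

*Proof.* The first claim follows from
$$|\hat\mu(t)|\,|e^{itr}-1|\le d_\mu(r) \tag{3.1}$$
for $t$ near $0$. For the second, by density we may assume $\nu=f\mu$ with $f\in C_c(\mathbb R)$. Then $d_\nu(r)\le\|f\|_\infty d_\mu(r)+\|f(\cdot-r)-f\|_\infty\|\mu\|$. ∎

After discarding a small part of $\mu$, the centre $r_0$ in the definition can be chosen independently of the accuracy.

**Lemma 3.2.** *Let $\mu$ be a continuous, symmetric, self-translating probability measure and $0<\varepsilon<1$. There are $r_0<0$, a symmetric Borel set $X$ with $\mu(X)>1-\varepsilon$ and a finite measure $\nu\sim\mu|_X$ such that all the sets*
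$$E_n=\{r\mid |r-r_0|+d_\nu(r-r_0)<1/n\}$$
*have positive $\mu$-measure.*

*Proof.* By symmetry there is $r_1$ such that $E=\{r<0\mid d_\mu(r-r_1)<\varepsilon\}$ has positive measure. Put $\kappa_r=\mu\wedge(\mu*\delta_{r_1-r})$. Both $\kappa_r$ and $\kappa_r*\delta_{r-r_1}$ are dominated by $\mu$. So
$$\Theta(r)=(r,\ \kappa_r,\ \kappa_r*\delta_{r-r_1})$$
takes values in the separable space $\mathbb R\times L^1(\mu)\times L^1(\mu)$. It is Borel, since the integrals of a non-negative function in $C_c(\mathbb R)$ against these measures are upper semicontinuous in $r$. Hence we can choose $r_0\in E$ with $\Theta(r_0)$ in the support of $\Theta_*\mu$.

Put $\kappa=\kappa_{r_0}$. Then $\|\mu-\kappa\|<\varepsilon$ and
$$d_\kappa(r-r_0)=\|\kappa*\delta_{r-r_1}-\kappa*\delta_{r_0-r_1}\|\le\|\kappa-\kappa_r\|+\|\kappa_r*\delta_{r-r_1}-\kappa*\delta_{r_0-r_1}\|.$$
Let $\nu$ be the sum of $\kappa$ and its reflection, so that $d_\nu\le2d_\kappa$, and let $X=\{d\nu/d\mu>0\}$. ∎

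Define *partial translations* on $L^2(\mu)$ by
$$(T_r\xi)(p)=\xi(p-r)\Big(\frac{d(\mu*\delta_r)}{d\mu}(p)\Big)^{1/2},$$
using the density of the absolutely continuous part. Differentiation along dyadic intervals gives a version of this density that is Borel in $(r,p)$. We also write $T_r$ for the compression of $T_r\otimes1$ to $H\subset L^2(\mu)\otimes\ell^2$. These are contractions satisfying
$$T_r^*=T_{-r},\qquad U_tT_rU_t^*=e^{itr}T_r. \tag{3.2}$$
For $0\le\xi\in L^2(\mu)$ and $\lambda=\xi^2\mu$, the inequality $\sqrt{ab}\ge\min(a,b)$ gives $\langle T_r\xi,\xi\rangle\ge\|\xi\|^2-\frac12d_\lambda(r)$. So in the situation of Lemma 3.2, Lemma 3.1 and linearity yield
$$\sup_{r\in E_n}\|T_{\pm(r-r_0)}\xi-\xi\|\longrightarrow0\quad\text{for all }\xi\in H_X:=1_X(P)H. \tag{3.3}$$

## 4 Free absorption of amenable algebras

In this section $\mu$ is continuous and self-translating. We write $M=\Gamma(H)''$ and $(\mathcal M,\varphi)=(Q,\tau)*(M,\varphi_U)$, where $\tau$ is a trace.

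**Proposition 4.1.** *Let $F\subset Q$ be a finite dimensional unital $*$-subalgebra, $\mathcal G\subset H$ a finite set and $\varepsilon>0$. There is $\gamma\in\operatorname{Aut}(\mathcal M)$ such that*

- *$\|\gamma\zeta-\zeta\|<\varepsilon$ for all $\zeta\in\mathcal G\cup\{\Omega\}$, and*
- *for every contraction $x\in F$ there is a contraction $y\in M$ with $\|(\gamma(y)-x)\Omega\|<\varepsilon$.*

*Proof.* Take $r_0$, $X$ and $E_n$ from Lemma 3.2. As $\mu(X)$ can be arbitrarily close to $1$, we may assume $\mathcal G\subset H_X$. We consider only $n>1/|r_0|$, so that $E_n\subset(-\infty,0)$.

Let $K_n$ be the spectral subspace of $E_n\cup-E_n$, let $H_n=H\ominus K_n$, and let $e_n$ be the projection onto $H_n$. Since $\mu$ is continuous, $e_n\to1$ strongly. Put $N_n=Q*\Gamma(K_n)''$ and $L_n=L^2(N_n)$, so that $\mathcal M=N_n*\Gamma(H_n)''$. We write $\approx$ between sequences of vectors whose difference tends to zero.

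*Step 1: a conjugating unitary.* Choose unit vectors $\eta_{n,1},\eta_{n,2}\in L^2(E_n,\mu)\subset K_n$ with disjoint supports. Put $c_{n,i}=W(\eta_{n,i})$ and $a_{n,i}=c_{n,i}^*c_{n,i}$. Then $F,c_{n,1},c_{n,2}$ are $*$-free, $S\eta_{n,i}\perp\eta_{n,i}$, and $\|S\eta_{n,i}\|\to q:=e^{r_0/2}<1$. So $(F,a_{n,1},a_{n,2})$ converges in moments to a free family $(F,a_1,a_2)$ in a tracial von Neumann algebra. Each $a_i$ is distributed as $c^*c$, where $c=\ell(\xi_1)+q\ell(\xi_2)^*$ for orthonormal $\xi_1,\xi_2$. This distribution has no atoms [Shl97, Theorem 4.8].

Thus $D=\{a_1,a_2\}''\cong L\mathbb F_2$ contains a trace preserving unital copy of $F$, and this copy is unitarily conjugate to $F$ in the II$_1$ factor $F*D$. By Kaplansky's theorem there is a formally self-adjoint polynomial $h$ in $F,a_1,a_2$ such that
$$\operatorname{dist}_2(e^{-ih}xe^{ih},D)<\varepsilon/2\quad\text{for all contractions }x\in F. \tag{4.1}$$
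Substituting $a_{n,i}$ for $a_i$ gives $h_n=h_n^*\in N_n$. Put $u_n=e^{ih_n}$.

*Step 2: compensating the frequencies.* Fix $n,i$ and write $\eta=\eta_{n,i}$. Identify $H_n\otimes L^2(\mu)$ with $L^2(\mu;H_n)$ and define contractions $A_\pm:H_n\to H_n\otimes K_n$ by
$$(A_+\xi)(r)=\eta(r)\,e_nT_{r_0-r}\xi,\qquad (A_-\xi)(r)=(S\eta)(r)\,e_nT_{-r_0-r}\xi.$$
On $H_n\otimes\mathcal F(K_n)$ put $\ell(A_\pm)(\xi\otimes\zeta)=A_\pm\xi\otimes\zeta$ and
$$\hat c_{n,i}=\ell(A_+)+\ell(A_-)^*.$$
Let $\xi,\xi'\in H_n$ and $f(r)=\langle T_{r_0-r}\xi,\xi'\rangle$. By (3.2), $\langle T_{-r_0-r}\xi',\xi\rangle=\overline{f(-r)}$. So the slice of $\hat c_{n,i}$ by $\langle\,\cdot\,\xi,\xi'\rangle$ equals $\ell(f\eta)+\ell(S(f\eta))^*=W(f\eta)$. Therefore
$$\hat c_{n,i}\in B(H_n)\bar\otimes\Gamma(K_n)''\subset B(H_n)\bar\otimes N_n.$$
Also by (3.2), $(U_t\otimes U_t)A_\pm=e^{\pm itr_0}A_\pm U_t$. So $\operatorname{Ad}U_t\otimes\sigma_t^\varphi$ multiplies $\hat c_{n,i}$ by $e^{itr_0}$.

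In the polynomial $h$, substitute $1\otimes x$ for $x\in F$ and $\hat c_{n,i}^*\hat c_{n,i}$ for $a_i$. We obtain a bounded sequence of self-adjoint elements $\hat h_n\in B(H_n)\bar\otimes N_n$ that commute with $U_t\otimes\Delta^{it}$ on $H_n\otimes L_n$.

*Step 3: comparing $\hat h_n$ with $h_n$.* Call a bounded sequence of pairs $(x_n,\hat x_n)\in N_n\times(B(H_n)\bar\otimes N_n)$ *admissible of weight $b>0$* if
$$\Omega x_n\approx b\,x_n\Omega\qquad\text{and}\qquad\hat x_n(e_n\xi\otimes\Omega)\approx e_n\xi\otimes x_n\Omega\quad\text{for all }\xi\in H_X.$$
If $(y_n,\hat y_n)$ is admissible of weight $b'$, then the product is admissible of weight $bb'$. Indeed, $\hat x_n$ commutes with the right action of $N_n$, so that
$$b'\hat x_n\hat y_n(e_n\xi\otimes\Omega)\approx\hat x_n(e_n\xi\otimes\Omega y_n)\approx e_n\xi\otimes x_n\Omega y_n\approx b'\,e_n\xi\otimes x_ny_n\Omega.$$
We have $\Omega W(\eta)=e^{P/2}\eta$. Together with (3.3), this shows that $(c_{n,i},\hat c_{n,i})$ and $(c_{n,i}^*,\hat c_{n,i}^*)$ are admissible of weights $q$ and $q^{-1}$. For $x\in F$, the pair $(x,1\otimes x)$ has weight $1$. Hence $(h_n,\hat h_n)$ is admissible of weight $1$.

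*Step 4: the automorphism.* Commuting bounded self-adjoint operators $Y,Z$ satisfy
$$\|(e^{iY}-e^{iZ})\zeta\|\le\|(Y-Z)\zeta\|. \tag{4.2}$$
So $h_n\Omega\approx\Omega h_n$ implies $u_n\Omega\approx\Omega u_n$.

On $L_n\otimes H_n\otimes L_n$, the operator $k_n=1\otimes\hat h_n$ is $N_n$-bimodular and commutes with $\Delta^{it}$. Hence
$$V_n=\exp\big(i(k_n-Jk_nJ)\big)$$
satisfies the assumptions of Lemma 2.4. Let $\vartheta_n$ be the resulting automorphism of $\mathcal M$ and put $\gamma_n=\operatorname{Ad}u_n\circ\vartheta_n$.

Let $\xi\in H_X$ and $\zeta_n=\Omega\otimes e_n\xi\otimes\Omega$. By Step 3, $k_n\zeta_n\approx\zeta_nh_n$. Applying this to $I\xi\in H_X$ gives $Jk_nJ\zeta_n\approx h_n\zeta_n$. The operator $k_n-Jk_nJ$ commutes with $\zeta\mapsto\zeta h_n-h_n\zeta$, so (4.2) gives $V_n\zeta_n\approx u_n^*\zeta_nu_n$. Thus $\gamma_n\zeta_n=u_n(V_n\zeta_n)u_n^*\approx\zeta_n$, that is, $\gamma_n\xi\to\xi$. Also $\gamma_n\Omega=u_n\Omega u_n^*\to\Omega$.

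For a contraction $x\in F$, let $y_n$ be the expectation of $u_n^*xu_n$ onto $\Gamma(K_n)''$. Then $\gamma_n(y_n)=u_ny_nu_n^*$. Since $u_n^*\Omega\approx\Omega u_n^*$,
$$\limsup_n\|(\gamma_n(y_n)-x)\Omega\|=\limsup_n\|(y_n-u_n^*xu_n)\Omega\|\le\varepsilon/2.$$
The inequality follows from (4.1) and convergence of moments, by comparing $y_n$ with polynomials in $a_{n,1},a_{n,2}$. The unit ball of $F$ is compact, so $\gamma=\gamma_n$ works for large $n$. ∎

**Theorem 4.2.** *If $\mu$ is continuous and self-translating and $(Q,\tau)$ is amenable, then $\mathcal M\cong M$.*

*Proof.* By [Con76], $Q$ is generated by an increasing sequence of finite dimensional subalgebras $F_j$. Proposition 4.1 gives automorphisms $\gamma_j$ with $\gamma_j\zeta\to\zeta$ for $\zeta\in\mathbb C\Omega\oplus H$, such that every $x\in\bigcup_jF_j$ is the strong limit of a bounded sequence $x_j\in\gamma_j(M)$.

Since $\gamma_j(W(\xi))\gamma_j\Omega=\gamma_j\xi$, we have $\gamma_j(W(\xi))\to W(\xi)$ strongly. Taking products shows that $\gamma_j\zeta\to\zeta$ on $L^2(M)$. Moreover, every $x$ in the algebra generated by the $F_j$ and the $W(\xi)$ is the strong limit of a bounded sequence $x_j\in\gamma_j(M)$. Then $x\Omega=\lim_j x_j\gamma_j\Omega$, and $x_j\gamma_j\Omega\in\gamma_jL^2(M)$. So Lemma 2.5 applies. ∎

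Amenability is necessary by Theorem 2.3, because $Q\subset\mathcal M^\varphi$.

## 5 Rigidity results

In this section $U$ is weakly mixing and not mixing, and $(M,\varphi)=(\Gamma(H)'',\varphi_U)$. For $\beta\in\operatorname{Aut}(M)$ put
$$w_t^\beta=[D(\varphi\circ\beta^{-1}):D\varphi]_t.$$
We will show that failure of the following condition makes $\mu$ self-translating, whereas its validity makes the free quasi-free state unique.

> **(L)** There is a neighbourhood $\mathcal O$ of $\mathrm{id}$ in $\operatorname{Aut}(M)$ such that $|\varphi(w_t^\beta)|\ge3/4$ for all $\beta\in\mathcal O$ and all $t\in\mathbb R$.

### 5.1 Weak limits of the representation

Let $\mathcal W$ be the weak closure of $\{U_t\mid t\in\mathbb R\}$. It is a compact metrisable subset of $L^\infty(\mu)$, closed under products and adjoints. Its positive elements are even functions.

**Lemma 5.1.** *For every $\varepsilon>0$ there are a positive non-zero $C\in\mathcal W$ and $0<\rho<1$ with $\mu(\{C>\rho\})<\varepsilon$.*

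*Proof.* This is clear if $\mathcal W$ contains a non-zero projection of measure less than $\varepsilon$. Otherwise Zorn's lemma gives a minimal non-zero projection $e\in\mathcal W$. The restriction of $U$ to $eH$ is not mixing: if $e\ne1$, then $U_{t_n}\to e$ forces $|t_n|\to\infty$.

Suppose that all non-zero elements of $e\mathcal W$ are unitary on $eH$. Then $e\mathcal W\setminus\{0\}$ is a locally compact group. By Weil's lemma [HR63, Theorem 9.1], the homomorphism $t\mapsto eU_t$ into this group is proper or has relatively compact range. In the first case $U|_{eH}$ is mixing. In the second case $0\notin e\mathcal W$, contradicting weak mixing.

So there is $C_0\in e\mathcal W$ such that $C=C_0^*C_0$ differs from $0$ and $e$. The projection $\lim_kC^k\in\mathcal W$ is strictly smaller than $e$, hence zero. Now take $\rho$ close to $1$. ∎

Fix a positive non-zero $C\in\mathcal W$, a number $0<\rho<1$ and a sequence with $U_{t_n}\to C$ weakly. Put $K=1_{\{C>\rho\}}H$ and $N=\Gamma(K)''$. We allow $K=0$.

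**Lemma 5.2.** *As $\beta\to\mathrm{id}$, we have $\liminf_n|\varphi(w^\beta_{t_n})|\to1$.*

*Proof.* Choose $R,b>0$ such that $\{p\in[-R,0)\mid C(p)\ge b\}$ has positive measure. Given $k$, choose unit vectors $\xi_1,\dots,\xi_k$ supported on disjoint subsets of this set. Fix $t$ and write $w=w_t^\beta$ and $\psi=\varphi\circ\beta^{-1}$. Put
$$x_i=W(\xi_i),\qquad x_i'=JW(IU_t\xi_i)J=r(U_t\xi_i)+r(\eta_i)^*,\qquad\eta_i=e^{P/2}IU_t\xi_i.$$
Each of the families $(\xi_i)$, $(S\xi_i)$, $(U_t\xi_i)$ and $(\eta_i)$ is orthogonal. Moreover $\|S\xi_i\|\le1$ and $\|\eta_i\|\le e^{R/2}$. If $P_\Omega$ denotes the projection onto $\mathbb C\Omega$, then
$$x_i^*x_i'=\langle U_t\xi_i,\xi_i\rangle P_\Omega+r(U_t\xi_i)\ell(\xi_i)^*+\ell(\xi_i)^*r(\eta_i)^*+\ell(S\xi_i)r(U_t\xi_i)+\ell(S\xi_i)r(\eta_i)^*.$$
Each of the last four terms, or its adjoint, has mutually orthogonal ranges as $i$ varies. With $b_t=\frac1k\sum_i\langle U_t\xi_i,\xi_i\rangle$ we get
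$$\Big\|\frac1k\sum_ix_i^*x_i'-b_tP_\Omega\Big\|\le4e^{R/2}k^{-1/2}.$$
By (2.1),
$$\langle\Delta_\psi^{it}\xi_i,\xi_i\rangle=\langle w\,U_t\xi_i,\xi_iw\rangle=\langle x_i^*x_i'w\Omega,\Omega w\rangle.$$
Since $\Delta_\psi^{it}=\beta\Delta_\varphi^{it}\beta^*$, the left side is within $2\|\beta\xi_i-\xi_i\|$ of $\langle U_t\xi_i,\xi_i\rangle$. Also $\langle P_\Omega w\Omega,\Omega w\rangle=|\varphi(w)|^2$. Averaging over $i$ yields
$$|b_t|\,(1-|\varphi(w_t^\beta)|^2)\le4e^{R/2}k^{-1/2}+2\max_i\|\beta\xi_i-\xi_i\|.$$
As $\lim_nb_{t_n}\ge b$, it suffices to take $k$ large and then $\beta$ close to the identity. ∎

### 5.2 Cocycles of automorphisms close to the identity

**Proposition 5.3.** *Let $\beta_j\to\mathrm{id}$. There are unitaries $v_j\in M$ tending strongly to $1$ such that, for large $j$, the automorphism $\beta_j'=\operatorname{Ad}v_j^*\circ\beta_j$ satisfies $w_t^{\beta_j'}\in N\cap\beta_j'(N)$ for all $t$.*

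*Proof.* Write $\beta=\beta_j$, $\psi=\varphi\circ\beta^{-1}$ and $w_t=w_t^\beta$. The symbol $o(1)$ refers to $j\to\infty$ and is uniform in the parameter $s$ below.

*Step 1: the cocycle is close to $N$.* Let $\zeta=w_s\Omega=\Delta_{\psi,\varphi}^{is}\Omega$. Then
$$\varphi(w_{t_n})=\langle\Delta_{\psi,\varphi}^{it_n}\zeta,\zeta\rangle=\langle\Delta_\varphi^{it_n}\zeta,w_{t_n}^*\zeta\rangle.$$
By (2.2), $\|\zeta-\Omega w_s\|=o(1)$. Hence
$$\|w_{t_n}^*\zeta-\overline{\varphi(w_{t_n})}\zeta\|\le(1-|\varphi(w_{t_n})|^2)^{1/2}+o(1).$$
Letting $n\to\infty$, Lemma 5.2 gives $\langle\mathcal F(C)\zeta,\zeta\rangle=1-o(1)$. If $e_N$ is the projection onto $L^2(N)$, then $\mathcal F(C)\le e_N+\rho(1-e_N)$. Therefore
$$\varphi(E_N(w_s)E_N(w_s)^*)=\|e_N(\Omega w_s)\|^2=1-o(1).$$

*Step 2: two invariant subalgebras.* Let $j$ be large and take $\omega$ and $z$ from Theorem 2.2. Since $M^\psi=\mathbb C$, $z$ is an isometry. Apply (2.4) to $M=N*\Gamma(H\ominus K)''$. As $U^{\mathcal X}$ has no eigenvector, $M^{\omega\circ E_N}\subset N$, and so $zz^*\in N$.

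Equip $M_2(M)$ with the state $\chi=\frac12(\psi\oplus\varphi)$ and put $\mathsf z=\operatorname{diag}(z,1)$. Conjugation by $\mathsf z$ identifies $(M_2(M),\chi)$ with a corner of $(M_2(M),\frac12(\omega\circ E_N\oplus\varphi))$, cut by a projection of $M_2(N)$ lying in the centraliser. So
$$\mathcal L_1=\mathsf z^*M_2(N)\mathsf z$$
is a $\sigma^\chi$-invariant von Neumann subalgebra containing $e_{11},e_{22}$, with lower right corner $N$. By (2.4), the restriction of $\Delta_\chi^{it}$ to $L^2(\mathcal L_1)^\perp$ is contained in the tensor product of $U|_{H\ominus K}$ with another unitary representation.

Let $Z$ be a weak limit point of $(\Delta_\chi^{it_n})_n$. It commutes with the projection onto $L^2(\mathcal L_1)$. Since $\|C|_{H\ominus K}\|\le\rho$, its norm on $L^2(\mathcal L_1)^\perp$ is at most $\rho$. So the spectral subspace $\mathcal K$ of $|Z|$ for $(\rho,1]$ lies in $L^2(\mathcal L_1)$.

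Applying Step 1 to $\beta^{-1}$ and transporting by $\beta$, we may exchange the roles of $(\varphi,N)$ and $(\psi,\beta(N))$. This gives an invariant subalgebra $\mathcal L_2$ containing $e_{11},e_{22}$, with upper left corner $\beta(N)$, such that $\mathcal K\subset L^2(\mathcal L_2)$.

*Step 3: the unitary.* Put $\mathcal L=\mathcal L_1\cap\mathcal L_2$. Alternating the two $\chi$-preserving expectations shows that $L^2(\mathcal L)=L^2(\mathcal L_1)\cap L^2(\mathcal L_2)\supset\mathcal K$. The unit vector $\eta=\sqrt2e_{12}\Omega_\chi$ satisfies $\langle\Delta_\chi^{it}\eta,\eta\rangle=\varphi(w_t)$. By Lemma 5.2, $\|Z\eta\|=1-o(1)$, so $\operatorname{dist}(\eta,\mathcal K)=o(1)$. Hence $E_{\mathcal L}(e_{12})=e_{12}\otimes y_0$ for a contraction $y_0$ with $\varphi(y_0)=1-o(1)$.

Both diagonal corners of $\mathcal L$ carry a state with trivial centraliser, so each is $\mathbb C$ or a type III factor. Since $y_0\ne0$, the algebra $\mathcal L$ is a factor in which $e_{11}$ and $e_{22}$ are equivalent. Its upper right corner is therefore $yD$, where $y\in M$ is unitary and $D$ is the lower right corner. By the Russo–Dye theorem, $y_0$ lies in the closed convex hull of $y\,\mathcal U(D)$. So there is a unitary $v\in yD$ with $\operatorname{Re}\varphi(v)=1-o(1)$.

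Both $e_{12}\otimes v$ and $\sigma_t^\chi(e_{12}\otimes v)=e_{12}\otimes w_t\sigma_t^\varphi(v)$ belong to $\mathcal L$. Thus $v^*w_t\sigma_t^\varphi(v)\in N$ and $w_t\sigma_t^\varphi(v)v^*\in\beta(N)$. Since $w_t^{\beta'}=v^*w_t\sigma_t^\varphi(v)$ and $\beta'(N)=v^*\beta(N)v$, the proof is complete. ∎

### 5.3 From cocycles to translations

**Proposition 5.4.** *If (L) fails, then $\mu$ is self-translating.*

*Proof.* Let $0<\varepsilon<1$ and choose $C,\rho$ by Lemma 5.1. Let $\xi\in L^2(\mu)\subset H$ be the normalised indicator function of $\{C\le\rho\}$. Then $\xi\in H\ominus K$, and its spectral measure $\lambda=\xi^2\mu$ satisfies $\|\lambda-\mu\|<2\varepsilon$.

There are $\beta_j\to\mathrm{id}$ and $s_j\in\mathbb R$ with $|\varphi(w_{s_j}^{\beta_j})|<3/4$. The perturbation of Proposition 5.3 changes $\varphi(w_t^\beta)=\langle\Delta_{\psi,\varphi}^{it}\Omega,\Omega\rangle$ into $\langle\Delta_{\psi,\varphi}^{it}v\Omega,v\Omega\rangle$, so the change is small uniformly in $t$. We can therefore find $\beta$ and $s$ such that
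$$w_t^\beta\in N\cap\beta(N)\ \text{ for all }t,\qquad|\varphi(w_s^\beta)|\le4/5,\qquad\delta:=2\|\beta\xi-\xi\|<\varepsilon/8.$$
Write $u=w_s^\beta$, $\psi=\varphi\circ\beta^{-1}$ and $\Delta=\Delta_\varphi$.

Use (2.3) for $M=N*\Gamma(H\ominus K)''$ to define unitaries
$$B_t=1\oplus(1\otimes U_t^{\mathcal X}\otimes1),\qquad V=\beta B_{-s}\beta^*B_s.$$
The operator $B_s$ is $N$-bimodular and commutes with $\Delta^{it}$. The operator $\beta B_{-s}\beta^*$ is $\beta(N)$-bimodular and commutes with $\Delta_\psi^{it}$. By (2.1) it follows that $V$ commutes with $\Delta^{it}$ and with left and right multiplication by $u$.

We have $B_s\xi=\Delta^{is}\xi$, so $V\xi=\Delta^{is}\beta B_{-s}\beta^*\xi$. The unitaries $\beta B_{-s}\beta^*$ and $\Delta_\psi^{-is}$ agree on $\beta\xi$, and $\Delta^{is}\Delta_\psi^{-is}\xi=u^*\xi u$. This gives the first of the following estimates, and the second follows from it by bimodularity:
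$$\|V\xi-u^*\xi u\|\le\delta,\qquad\|V^*\xi-u\xi u^*\|\le\delta. \tag{5.1}$$

Consider $G(a,b)=\langle VU_a\xi,u^*(U_b\xi)u\rangle$. The commutation properties of $V$ give two expressions for it:
$$G(a,b)=\langle\Delta^{ia}B_{-b}V\xi,\ u^*\xi u\rangle=\langle\Delta^{-ib}B_a(u\xi u^*),\ V^*\xi\rangle. \tag{5.2}$$
So $G(a,b)=\int e^{iap-ibp'}\,d\mathfrak m(p,p')$ for a complex measure $\mathfrak m$. Let $\nu_1$ and $\nu_2$ be the spectral measures of $u^*\Omega\otimes\Omega u$ and $u\Omega\otimes\Omega u^*$ for $\Delta^{it}\otimes\Delta^{it}$ on $L^2(N)\otimes L^2(N)$. By (5.1) and (5.2), $\mathfrak m$ is within $\delta$ in total variation of each of the following measures:

- the law of $(p'+r,p')$ for $(r,p')$ distributed according to $\nu_1\times\lambda$;
- the law of $(p,p+r)$ for $(r,p)$ distributed according to $\nu_2\times\lambda$.

In the coordinates $(p-p',p)$ these are $\int\delta_r\times(\lambda*\delta_r)\,d\nu_1(r)$ and $\check\nu_2\times\lambda$, where $\check\nu_2$ is the reflection of $\nu_2$. Comparing first marginals gives $\|\nu_1-\check\nu_2\|\le2\delta$. Consequently
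$$\int d_\lambda(r)\,d\nu_1(r)=\Big\|\int\delta_r\times(\lambda*\delta_r)\,d\nu_1(r)-\nu_1\times\lambda\Big\|\le4\delta<\varepsilon/2.$$

The orthogonal complement of $\Omega\otimes\Omega$ in $L^2(N)\otimes L^2(N)$ is a sum of tensor powers of $K$. So $\nu_1=|\varphi(u)|^4\delta_0+\nu'$, where $\nu'\ll\sum_{k\ge1}2^{-k}\mu^{*k}$ has mass greater than $1/2$. Hence $\nu'(\{d_\lambda<\varepsilon\})>0$, and $\mu^{*k}(\{d_\mu<5\varepsilon\})>0$ for some $k\ge1$. By Fubini's theorem, a translate of $\{d_\mu<5\varepsilon\}$ has positive $\mu$-measure. ∎

### 5.4 Uniqueness of the free quasi-free state

**Proposition 5.5.** *If (L) holds, then every free quasi-free state on $M$ is unitarily conjugate to $\varphi$.*

*Proof.* Write $(M,\psi)=(\Gamma(H')'',\varphi_{U'})$ and suppose that $\psi$ is not conjugate to $\varphi$. By Theorem 2.3, $(M,\psi)=A*\Gamma(H'_0)''$, where $H_0'$ is weakly mixing and $A=M^\psi$ is $\mathbb C$ or $\Gamma(\mathbb 1)''$. By Lemma 2.1, $\Delta_{\psi,\varphi}$ has no eigenvector. Neither has $\Delta_{\varphi,\psi}=J\Delta_{\psi,\varphi}^{-1}J$.

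Put $v_t=[D\varphi:D\psi]_t$ and $\zeta_t=\Omega_\varphi v_t$. Shrink $\mathcal O$ so that $\|\beta\Omega_\varphi-\Omega_\varphi\|\le1/4$ on $\mathcal O$. If $\beta\in\mathcal O$ preserves $\psi$, then $w_t^\beta=\beta(v_t)v_t^*$ and
$$|\langle\beta\zeta_t,\zeta_t\rangle|=|\langle(\beta\Omega_\varphi)w_t^\beta,\Omega_\varphi\rangle|\ge1/2\quad\text{for all }t. \tag{5.3}$$

For $0<\theta<\pi/2$, the operator $\mathcal F(\cos\theta)$ on $L^2(M)=\mathcal F(H')$ is a weak limit of $\psi$-preserving automorphisms. To see this, choose odd functions $f_n$ with values $\pm\theta$ off $0$ that tend weak$^*$ to zero for the continuous spectral measure of $H_0'$. The unitaries $e^{if_n(P')}$ commute with $U'$ and the conjugation, and they tend weakly to $\cos\theta$. Their second quantisations settle the claim for $\Gamma(H_0')''$. If $A$ is diffuse, $\mathcal F(\cos\theta)|_{L^2(A)}$ is a Markov operator, hence a weak limit of measure preserving transformations [Bro66]. Take the free products of these automorphisms.

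The set $\mathcal O$ contains all automorphisms in some weakly open neighbourhood of $1$. Fix $k\ge2$ so large that this neighbourhood contains $\mathcal F(\cos\theta)$ for $\theta=\pi/(2k)$. Then (5.3) gives $\langle\mathcal F(\cos\theta)\zeta_t,\zeta_t\rangle\ge1/2$ for all $t$.

Let $\tilde M=\Gamma(H'\oplus H')''$, containing $M$ as the first free factor, and let $\alpha_s$ be induced by the rotation of $H'\oplus H'$ by the angle $s$. Put $\varphi_s=\varphi\circ E_M\circ\alpha_{-s}$. By (2.4) and the absence of eigenvectors, $\tilde M^{\varphi_0}=M^\varphi=\mathbb C$. So all $\varphi_s$ have trivial centraliser. By (2.1),
$$\langle\Delta_{\varphi_\theta,\varphi_0}^{it}\Omega_{\varphi_\theta},\Omega_{\varphi_0}\rangle=\langle\Omega_{\varphi_\theta}\alpha_\theta(v_t)v_t^*,\Omega_{\varphi_0}\rangle=\langle\alpha_\theta\zeta_t,\zeta_t\rangle=\langle\mathcal F(\cos\theta)\zeta_t,\zeta_t\rangle\ge1/2.$$
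The mean ergodic theorem and Lemma 2.1 show that $\varphi_\theta$ is conjugate to $\varphi_0$. Applying $\alpha_\theta$ repeatedly, so is $\varphi_{\pi/2}$.

But $\tilde M=\alpha_{\pi/2}(M)*M$, and reduced words give a decomposition
$$L^2(\tilde M)=L^2(\alpha_{\pi/2}(M))\otimes\mathcal Y\otimes L^2(M).$$
On it, $\Delta^{it}_{\varphi_{\pi/2},\varphi_0}$ is a tensor product whose first factor is a copy of $\Delta^{it}_{\varphi,\psi}$. So it has no eigenvector, which contradicts Lemma 2.1. ∎

**Theorem 5.6.** *If $U$ is weakly mixing and not mixing, then conditions (1) to (4) of Theorem B are equivalent.*

*Proof.* Theorem 4.2 shows that (1) implies (2). Taking $Q=\Gamma(\mathbb 1)''$ gives (3). Condition (3) implies (4), since $\varphi_{U\oplus\mathbb 1}$ has a non-trivial centraliser. If (4) holds, then (L) fails by Proposition 5.5, and Proposition 5.4 gives (1). ∎

## 6 Examples with singular spectrum

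Let $\mu_\Sigma=\sum_{\alpha\in\Sigma}c_\alpha\mu_\alpha$ be as in the introduction and write $q_n=2^{n^2}$.

**Theorem 6.1.** *The measure $\mu_\Sigma$ is continuous, all its convolution powers are singular, and its representation is not mixing.*

- *If $\Sigma$ has no least element, then $\Gamma(\mu_\Sigma,1)''\cong\Gamma(\mu_\Sigma+\delta_0,1)''$.*
- *If $\Sigma$ has a least element, these factors are not isomorphic, and all free quasi-free states on $\Gamma(\mu_\Sigma,1)''$ are unitarily conjugate.*

*The factors $\Gamma(\mu_\Sigma,1)''$ for $\Sigma=\{a/j\mid j\ge1\}$, $0<a\le1$, are pairwise non-isomorphic.*

*Proof.* Let $k$ be a random integer with law proportional to $e^{-|k|/b}$. Summing geometric series gives
$$\max_l\mathbb P(k=l)\le\frac1{2b},\qquad\mathbb E|k|\le b,\qquad\mathbb E\,e^{isk}=\Big(1+\frac{\sin^2(s/2)}{\sinh^2(1/2b)}\Big)^{-1}. \tag{6.1}$$
An atom of a sum of independent variables is no larger than the largest atom of any summand. So $\mu_\alpha$ is continuous. Moreover,
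$$q_n\,\mathbb E\Big|\sum_{m>n}k_m/q_m\Big|\le2^{1-n}. \tag{6.2}$$
Thus $\hat\mu_\Sigma(2\pi q_n)\to1$, and the representation is not mixing. It also follows that $e^{2\pi iq_np}\to1$ in measure for every convolution power of $\mu_\Sigma$. By the Riemann–Lebesgue lemma, these powers are singular.

For $0<\gamma\le1$ put $t_n=2\pi q_{n-1}\lfloor2^{(2-\gamma)n}\rfloor$. Then $t_n\le4\pi q_n$ and $t_n/q_n\sim4\pi2^{-\gamma n}$. By (6.2), the difference between $\exp(it_n\sum_mk_m/q_m)$ and $\exp(it_nk_n/q_n)$ tends to zero in probability. Independence and (6.1) show that, weak$^*$ in $L^\infty(\mu_\alpha)$,
$$e^{it_np}\longrightarrow\begin{cases}1&\text{if }\alpha<\gamma,\\ \kappa:=(1+16\pi^2)^{-1}&\text{if }\alpha=\gamma,\\0&\text{if }\alpha>\gamma.\end{cases} \tag{6.3}$$

Assume that $\Sigma$ has no least element. Given $\varepsilon>0$, take a finite set $\Sigma_0\subset\Sigma$ of weight greater than $1-\varepsilon$, with minimum $\alpha_0$, and take $\gamma\in\Sigma$ with $\gamma<\alpha_0$. Let $(l_n)$ be the random digits defining $\mu_\gamma$. Since $\sum_n2^{-\alpha_0n}\mathbb E|l_n|<\infty$ and any finite number of digits vanish with positive probability, the event $\sum_n|l_n|2^{-\alpha_0n}<\varepsilon$ has positive probability.

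On this event, and for $\alpha\in\Sigma_0$, shifting the digits of $\mu_\alpha$ by $(l_n)$ multiplies the probability of each cylinder by at most $e^\varepsilon$. So $r=\sum_nl_n/q_n$ satisfies $\mu_\alpha*\delta_r\le e^\varepsilon\mu_\alpha$. Hence
$$d_{\mu_\Sigma}(r)\le2(e^\varepsilon-1)+2\varepsilon$$
on a set of positive $\mu_\Sigma$-measure, and $\mu_\Sigma$ is self-translating.

Now assume that $\gamma=\min\Sigma$ exists. Suppose that $d_{\mu_\Sigma}(r-r_0)<\varepsilon$ on a set $E$ of positive measure. By (6.3), $\hat\mu_\Sigma(t_n)\to c_\gamma\kappa$. Using (3.1) and then (6.3) again,
$$\Big(1-\frac\varepsilon{c_\gamma\kappa}\Big)\mu_\Sigma(E)\le\lim_n\Big|\int_Ee^{it_nr}\,d\mu_\Sigma(r)\Big|\le\kappa\,\mu_\Sigma(E).$$
So $\varepsilon\ge c_\gamma\kappa(1-\kappa)$, and $\mu_\Sigma$ is not self-translating. Both items now follow from Theorem 5.6.

Finally, Connes' $\tau$-invariant of $\Gamma(U)''$ is the weakest topology on $\mathbb R$ making $U$ strongly continuous [Vae05, Théorème 2.7]. Let $a<\gamma<a'$. By (6.3), $U_{t_n}\to1$ strongly for the set $\{a/j\}$ but not for the set $\{a'/j\}$. So the $\tau$-invariants differ. ∎
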